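\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}
\newtheorem*{cor*}{Corollary}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\smallskip}

\title{A Ricci Pinching Theorem in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete K\"ahler manifold of complex dimension at least two with $\Ric\ge\ve Rg\ge0$, for some $\ve>0$, is compact or Ricci-flat. This settles the K\"ahler case of the higher-dimensional version of Hamilton's pinching conjecture. We reach the same conclusion for complete Riemannian manifolds of dimension $n\ge4$ with $R\ge0$ and $|\Ric|^2\le\kappa R^2$, where $\kappa<1/(n-1)$, and this constant is optimal. Neither result assumes anything about the rest of the curvature tensor or about volume growth. The proofs resemble the rigidity argument of the positive energy theorem for fourth-order gravity, but apply to manifolds with no prescribed structure at infinity.
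\end{abstract}

\section{Introduction}

This paper concerns a scale-invariant counterpart of Myers' theorem, in which the Ricci tensor is compared with its own trace. Given $\ve>0$, call a Riemannian manifold $(M^n,g)$ \emph{$\ve$-pinched} if
\begin{equation}\label{pinch}
R\ge0\qquad\text{and}\qquad \Ric\ge\ve R\,g,
\end{equation}
where $R$ is the scalar curvature. Hamilton conjectured that a complete $\ve$-pinched three-manifold is compact or flat (see \cite{CLN}). After work of Chen--Zhu \cite{CZ} and Lott \cite{Lott}, this was proved by Deruelle--Schulze--Simon \cite{DSS1} for bounded curvature and by Lee--Topping \cite{LT1} in general. Huisken--Koerber \cite{HK} gave a proof by inverse mean curvature flow.

For $n\ge4$, the corresponding problem asks whether a complete $\ve$-pinched manifold must be compact or Ricci-flat. The affirmative results known to us all control more than the Ricci tensor. They assume a small Weyl tensor \cite{CZ}, a pinched curvature operator \cite{NW}, PIC1 pinching \cite{LT2,DSS2}, or local conformal flatness \cite{MC}. The K\"ahler case was studied by Ni--Shi--Tam \cite{NST} under non-negative bisectional curvature and further hypotheses. Our main result solves the K\"ahler case completely.

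\begin{theorem}[K\"ahler pinching]\label{thmK}
Let $(M,g)$ be a complete K\"ahler manifold of complex dimension $N\ge2$ which is $\ve$-pinched for some $\ve>0$. Then $M$ is compact or $g$ is Ricci-flat.
\end{theorem}

The restriction $N\ge2$ is necessary, since every surface with $R\ge 0$ is $\frac12$-pinched. The Eguchi--Hanson metric shows that ``Ricci-flat'' cannot be replaced by ``flat''.

Without a complex structure, we determine the optimal constant when pinching is measured by the norm of the Ricci tensor.

\begin{theorem}[Riemannian pinching]\label{thmR}
Let $(M^n,g)$, $n\ge4$, be a complete Riemannian manifold with $R\ge0$ and
\[
|\Ric|^2\le\kappa R^2\qquad\text{for some constant }\kappa<\frac1{n-1}.
\]
Then $M$ is compact or $g$ is Ricci-flat.
\end{theorem}

The cylinder $\mathbb R\times S^{n-1}$ shows that $\kappa=1/(n-1)$ is not allowed. Theorem \ref{thmR} gives the following answer to the original question.

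\begin{cor*}
A complete $\ve$-pinched manifold of dimension $n\ge4$ with $\ve>\frac{n-2}{n(n-1)}$ is compact or Ricci-flat. In dimension four this covers every $\ve>\frac16$.
\end{cor*}

For manifolds with Euclidean volume growth the range is wider.

\begin{theorem}\label{thmE}
Let $(M^n,g)$, $n\ge4$, be complete and $\ve$-pinched with $\ve>\frac1{2(n-1)}$. If $g$ has Euclidean volume growth, then it is Ricci-flat.
\end{theorem}

We do not settle the Riemannian, non-K\"ahler, problem for smaller values of $\ve$.

Our starting point is the rigidity argument in the positive energy theorem of Avalos--Laurain--Lira \cite{ALL}, which builds on \cite{HR,GM,HY}. Let $g$ be an asymptotically Euclidean (AE) metric with $R\ge 0$. These authors pass to the scalar-flat conformal metric $\tilde g$, whose $Q$-curvature is a negative multiple of $|\Ric_{\tilde g}|^2$. The transformation law of $Q$ has divergence form, and the resulting flux at infinity is their fourth-order energy. In dimension four the energy vanishes, and their identity becomes
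\begin{equation}\label{ALLid}
\int_M\big(R^2-3|\Ric|^2\big)\,dV_g=-3\int_M|\Ric_{\tilde g}|_{\tilde g}^2\,dV_{\tilde g}\le0 .
\end{equation}
Pinching is not discussed in \cite{ALL}, but \eqref{ALLid} is already Theorem \ref{thmR} for AE four-manifolds. For $n\ge5$ their identity carries a weight, which is a power $\frac{n-4}{n-2}$ of the conformal factor.

Our proofs of Theorems \ref{thmK} and \ref{thmR} resemble this scheme: we remove the scalar curvature with a potential, so that a quadratic curvature expression becomes minus a square, and show that the flux vanishes. On a K\"ahler manifold with Ricci form $\rho$, the equation $\Delta\psi=R$ says exactly that the conformal metric $e^{\psi/N}g$ has zero Chern scalar curvature. The form $\rho^2\wedge\omega^{N-2}$ then plays the role of $Q$, and we iterate the argument up to the scale-invariant form $\rho^N$. In the Riemannian case we impose scalar-flatness to first order, and we restore scale invariance with the power $\frac{n-4}{n-2}$ of a Green function. The main difficulty in both cases is that $M$ may collapse at infinity, so the decay that \cite{ALL} assumes has to be extracted from \eqref{pinch}.

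Several ingredients come from elsewhere. The Poisson equation $\Delta\psi=R$ was used for K\"ahler gap theorems in \cite{MSY,NST}. The unweighted Riemannian identity \eqref{DT} below is a local form of the almost-Schur lemma of De Lellis--Topping \cite{DT}, which Ge--Wang \cite{GW} related to conformal geometry in dimension four. Our iteration is modelled on the proof of the Khovanskii--Teissier inequalities from the mixed Hodge--Riemann relations \cite{Ti,DN}. Let us also mention two recent results on complete four-manifolds with $R\ge0$. Jiang--Li--Wang \cite{JLW} proved compactness when $Q\ge1$, and Li \cite{Li} extended the Green function identity of \cite{HY} to open manifolds with $Q\ge0$. These hypotheses involve $\Delta R$, and they do not follow from \eqref{pinch}.

The comparison geometry and linear algebra that we need are collected in Appendices A and B.

\section{Preliminaries}

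\noindent\textbf{Notation and conventions:}
\begin{itemize}
\item Manifolds are smooth, connected, without boundary, and of real dimension $n\ge4$. We write $\Delta=\Div\,\nabla$ and omit the volume element from integrals.
\item $B(x,r)$ is a geodesic ball and $V(x,r)$ is its volume. For $s>0$ and a ball $B$, we set $\|h\|_{s,B}=\big(\mathrm{vol}(B)^{-1}\int_B|h|^s\big)^{1/s}$.
\item A \emph{cut-off for $B(x,r)$} is a function $\chi\in C_c^\infty(B(x,2r))$ with $0\le\chi\le1$, $\chi=1$ on $B(x,r)$ and $|\nabla\chi|\le2/r$.
\item $S_0$ is the trace-free part of a symmetric $2$-tensor $S$, and $E=\Ric_0$. We also set
\[
L=\frac{R}{2(n-1)},\qquad A=\frac{\Ric-Lg}{n-2},\qquad T=\frac R2g-\Ric=(n-2)(Lg-A).
\]
The contracted Bianchi identity says that $\Div\,T=0$.
\item In the K\"ahler case $n=2N$, the K\"ahler and Ricci forms are $\omega$ and $\rho$, and $dd^c=i\partial\bar\partial$. Condition \eqref{pinch} gives $\ve R\,\omega\le\rho\le R\,\omega$.
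\item The positive constants $c,C$ may change from line to line. Unless stated otherwise, they depend only on $n$ and on the pinching constants $\ve,\kappa$.
\end{itemize}

\begin{defn}
We call $(M,g)$ \emph{admissible} if it is complete, non-compact, $\ve$-pinched, and satisfies one of the following:
\begin{itemize}
\item[(K)] $g$ is K\"ahler;
\item[(S)] $|\Ric|^2\le\kappa R^2$ for a constant $\kappa<\frac n{4(n-1)}$.
\end{itemize}
\end{defn}

A non-compact manifold satisfying the hypotheses of any of the three theorems is admissible. Indeed, $|\Ric|^2=|E|^2+R^2/n$, and the eigenvalues of $E$ are bounded by $\sqrt{(n-1)/n}\,|E|$. Hence the hypothesis of Theorem \ref{thmR} implies \eqref{pinch} for some $\ve=\ve(n,\kappa)>0$. It also implies (S), because $n\ge4$. In the other direction, \eqref{pinch} says that $\Ric-\ve Rg$ is non-negative with trace $(1-n\ve)R$, so that
\[
|\Ric|^2\le\Big(\frac1n+\frac{n-1}n(1-n\ve)^2\Big)R^2 .
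\]
We may assume $\ve\le1/n$. The coefficient is then smaller than $\frac n{4(n-1)}$ when $\ve>\frac1{2(n-1)}$, and smaller than $\frac1{n-1}$ when $\ve>\frac{n-2}{n(n-1)}$. The last observation deduces the Corollary from Theorem \ref{thmR}.

Since $|\Ric|\le R$ on an admissible manifold, in each theorem it is enough to prove that $R\equiv0$.

\section{The pinching theorem}

We begin with the K\"ahler counterpart of \eqref{ALLid}. The case $j=2$, $f=1$ below is the conformal change to zero Chern scalar curvature. The additional parameters are needed for the iteration.

\begin{prop}\label{gauge}
Let $g$ be an $\ve$-pinched K\"ahler metric. For an integer $2\le j\le N$ and $\Lambda>0$, set
\begin{equation}\label{Omega}
\Omega=(\Lambda\omega+\rho)^{j-2}\wedge\omega^{N-j},\qquad w=(\Lambda+R)^{j-2}.
\end{equation}
Suppose that $f$ and $\psi$ are smooth functions on an open set $U$, and that
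\begin{equation}\label{prim}
(f\rho-dd^c\psi)\wedge\omega\wedge\Omega=0 .
\end{equation}
Then, for every $\chi\in C_c^\infty(U)$,
\begin{equation}\label{cacc}
\int\chi^2f^2R^2w\le C\int\chi^2R\,|\nabla f|\,|\nabla\psi|\,w+C\int|\nabla\chi|^2|\nabla\psi|^2w .
\end{equation}
The constant $C$ does not depend on $\Lambda$.
\end{prop}

\begin{proof}
Put $\beta=f\rho$ and $\gamma=\beta-dd^c\psi$. The form $(\Lambda\omega+\rho)/(\Lambda+R)$ lies between $\ve\omega$ and $\omega$. Lemma \ref{HRlemma} therefore gives $|\Omega|\le Cw$ and
\[
\beta^2\wedge\Omega\ge c\,f^2R^2w\,\omega^N,\qquad \gamma^2\wedge\Omega\le-c\,|\gamma|^2w\,\omega^N .
\]
Since $d\Omega=0$ and $d\gamma=d\beta=df\wedge\rho$, we have
\[
(\beta^2-\gamma^2)\wedge\Omega
=d\big(d^c\psi\wedge(\beta+\gamma)\wedge\Omega\big)+2\,d^c\psi\wedge df\wedge\rho\wedge\Omega .
\]
Multiplying by $\chi^2$ and applying Stokes' theorem, we find
\[
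\int\chi^2(f^2R^2+|\gamma|^2)w\le C\int|\chi||\nabla\chi||\nabla\psi|\,(|f|R+|\gamma|)\,w+C\int\chi^2R|\nabla f||\nabla\psi|\,w .
\]
Young's inequality now gives \eqref{cacc}.
\end{proof}

The next result takes the place of the decay conditions on an AE end.

\begin{prop}\label{decay}
If $(M,g)$ is admissible, then for all $x\in M$ and $r>0$,
\begin{equation}\label{morrey}
\|R\|_{2,B(x,r)}\le C\,\|R\|_{1/4,B(x,4r)}\le C\,r^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Write $B'=B(x,2r)$ and $s=\frac{2n}{n+2}$. Let $\psi\in W^{1,2}_0(B')$ solve $\Delta\psi=R$ in case (K), and $\Delta\psi=L$ in case (S). By Lemma \ref{comp}(c), this function exists, and testing its equation with $\psi$ gives
\begin{equation}\label{gradpsi}
\|\nabla\psi\|_{2,B'}\le Cr\,\|R\|_{s,B'}.
\end{equation}
It is smooth in $B'$.

\step{The reverse H\"older inequality}
Let $\chi$ be a cut-off for $B(x,r)$. We claim that
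\begin{equation}\label{cacc0}
\int\chi^2R^2\le C\int|\nabla\chi|^2|\nabla\psi|^2 .
\end{equation}
In case (K), this is \eqref{cacc} with $j=2$ and $f=1$. In case (S), put $p=\nabla\psi$ and $H=\nabla^2\psi$. The Bianchi identity and Bochner's formula give
\begin{equation}\label{BB}
\Div\big(T(p)\big)=\langle T,H\rangle,\qquad \Div\big(H(p)-Lp\big)=|H|^2-L^2+\Ric(p,p).
\end{equation}
Hence the field $Z=\frac2{n-2}T(p)+H(p)-Lp$ satisfies
\begin{equation}\label{DT}
\Div Z=L^2-|A|^2+|A-H|^2+\Ric(p,p).
\end{equation}
Here $A-H$ is trace-free; it is the first-order approximation of the Schouten tensor of $e^{2\psi}g$. Moreover,
\[
(n-2)^2\big(L^2-|A|^2\big)=\frac{n}{4(n-1)}R^2-|\Ric|^2\ge cR^2 .
\]
Thus $\Div Z\ge c(R^2+|A-H|^2)$, while $|Z|\le C(R+|A-H|)|p|$. Integrating against $\chi^2$ proves \eqref{cacc0}.

Combining \eqref{gradpsi} with \eqref{cacc0} and interpolating, we obtain for every $\eta>0$
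\[
\|R\|_{2,B(x,r)}\le C\|R\|_{s,B(x,2r)}\le\eta\,\|R\|_{2,B(x,2r)}+C_\eta\|R\|_{1/4,B(x,2r)} .
\]
This holds on every ball. Now fix a ball $B(o,\varrho)$. If $d(o,x)+2r\le\varrho$, then the Bishop--Gromov inequality gives
\[
r^{4n}\|R\|_{1/4,B(x,2r)}\le C\varrho^{4n}\|R\|_{1/4,B(o,\varrho)} .
\]
For small $\eta$, Lemma \ref{absorb} therefore applies to $\Theta(x,r)=r^{4n}\|R\|_{2,B(x,r)}$. It yields $\|R\|_{2,B(o,\varrho/4)}\le C\|R\|_{1/4,B(o,\varrho)}$, which is the first inequality in \eqref{morrey}.

\step{The estimate along geodesics}
Consider a unit speed geodesic issuing from $x$. Let $\ell$ be the minimum of $r$ and its cut distance, and let $\mathcal J(t)$ be the volume density along it in polar coordinates. The second variation formula and \eqref{pinch} give $\int_0^\ell R\sin^2(\pi t/\ell)\,dt\le C/\ell$. By H\"older's inequality,
\[
\int_0^\ell R^{1/4}dt\le\Big(\frac C\ell\Big)^{1/4}\Big(\int_0^\ell\sin^{-2/3}(\pi t/\ell)\,dt\Big)^{3/4}\le C\ell^{1/2}.
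\]
Since $\Ric\ge0$, the function $\mathcal J^{1/(n-1)}$ is concave on $[0,\ell]$, and hence $\max\mathcal J\le\frac n\ell\int_0^\ell\mathcal J\,dt$. It follows that
\[
\int_0^\ell R^{1/4}\mathcal J\,dt\le C\ell^{-1/2}\int_0^\ell\mathcal J\,dt\le C\int_0^\ell t^{-1/2}\mathcal J\,dt .
\]
We integrate over all directions and apply Lemma \ref{comp}(a) on dyadic annuli. This gives
\[
\int_{B(x,r)}R^{1/4}\le C\int_{B(x,r)}d(x,\cdot)^{-1/2}\le Cr^{-1/2}V(x,r),
\]
which proves the second inequality in \eqref{morrey}.
\end{proof}

The bound \eqref{morrey} is a Fefferman--Phong condition, so it implies a Hardy inequality. We follow the argument of Chiarenza--Frasca \cite{CF}, in a form that is unaffected by collapse.

\begin{prop}\label{hardy}
If $(M,g)$ is admissible, then every compactly supported Lipschitz function $f$ satisfies
\begin{equation}\label{H1}
\int Rf^2\le C\int|\nabla f|^2 .
\end{equation}
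\end{prop}

\begin{proof}
Write
\[
\mathsf A_th(x)=\|h\|_{1,B(x,t)},\qquad \mathsf Mh=\sup_{t>0}\mathsf A_th,\qquad [h]=\sup_{x,r}r^2\|h\|_{2,B(x,r)} .
\]
Then $[R]\le C$ by \eqref{morrey}. We also have $[\mathsf Mh]\le K[h]$ for some $K=K(n)$. Indeed, on $B(x,r)$ the averages with $t>r$ are at most $r^{-2}[h]$. Those with $t\le r$ involve only the restriction of $h$ to $B(x,2r)$, and $\mathsf M$ is bounded on $L^2$ because the measure is doubling.

The function $W=\sum_{k\ge0}(2K)^{-k}\mathsf M^kR$ consequently satisfies $R\le W$, $[W]\le C$ and $\mathsf MW\le2KW$. Therefore, almost everywhere,
\begin{equation}\label{hedberg}
\int_0^\infty\mathsf A_tW\,dt\le C\int_0^\infty\min\{W,t^{-2}\}\,dt\le CW^{1/2}.
\end{equation}

Let $F=f^2$. The averages of $F$ over $B(x,t)$ tend to $F(x)$ as $t\to0$. They tend to $0$ as $t\to\infty$, since $M$ has infinite volume. Applying Lemma \ref{comp}(b) on dyadic balls and telescoping, we get
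\[
F\le C\int_0^\infty\mathsf A_t|\nabla F|\,dt .
\]
Volume doubling and Fubini's theorem give $\int W\,\mathsf A_th\le2^n\int h\,\mathsf A_tW$ for $h\ge0$. Together with \eqref{hedberg}, this yields
\[
\int Wf^2\le C\int|\nabla F|\,W^{1/2}\le C\Big(\int Wf^2\Big)^{1/2}\Big(\int|\nabla f|^2\Big)^{1/2}.
\]
The left side is finite because $W\in L^2_{\rm loc}$, and \eqref{H1} follows.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thmK}]
Assume that $M$ is non-compact, so that it is admissible.

\step{Weighted Hardy inequalities}
We claim that for $1\le j\le N$, every $\Lambda>0$ and every compactly supported Lipschitz function $f$,
\begin{equation}\tag{$H_j$}
\Lambda\int R^jf^2\le C\int(\Lambda+R)^j|\nabla f|^2 .
\end{equation}
The case $j=1$ follows from \eqref{H1}. Let $j\ge2$, and if $j\ge3$ assume that $(H_{j-2})$ holds. By approximation we may take $f\in C_c^\infty(M)$. With $\Omega$ and $w$ as in \eqref{Omega}, set
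\[
X=\int f^2R^2w,\qquad Y=\int|\nabla f|^2R^2w,\qquad D=\int|\nabla f|^2,
\]
and write $\|\nabla\psi\|_w^2=\int|\nabla\psi|^2w$.

The form $\omega\wedge\Omega$ is closed and comparable to $w\,\omega^{N-1}$. Hence \eqref{prim} is an elliptic equation for $\psi$ in divergence form. Solve it with zero boundary values on a smooth bounded domain containing the support of $f$, and extend the solution by zero. Testing the equation with $\psi$ gives
\begin{equation}\label{test}
\|\nabla\psi\|_w^2\le C\int R|f||\psi|\,w\le C\Lambda^{j-2}\int R|f||\psi|+C\int R^{j-1}|f||\psi| .
\end{equation}
When $j=2$, the last term can be omitted. We apply \eqref{H1} to both $f$ and $\psi$ and use $w\ge\Lambda^{j-2}$ to get
\[
\Lambda^{j-2}\int R|f||\psi|\le C\Lambda^{j-2}D^{1/2}\Big(\int|\nabla\psi|^2\Big)^{1/2}\le C(\Lambda^{j-2}D)^{1/2}\|\nabla\psi\|_w .
\]
When $j\ge3$, we apply $(H_{j-2})$ to $\psi$ and obtain
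\[
\int R^{j-1}|f||\psi|\le\Big(\int R^jf^2\Big)^{1/2}\Big(\int R^{j-2}\psi^2\Big)^{1/2}\le C\Lambda^{-1/2}X^{1/2}\|\nabla\psi\|_w .
\]
Inserting these estimates in \eqref{test}, we find
\begin{equation}\label{energy}
\|\nabla\psi\|_w\le C\Lambda^{-1/2}X^{1/2}+C(\Lambda^{j-2}D)^{1/2}.
\end{equation}

This bound does not depend on the domain. Let the domains exhaust $M$, and subtract from each solution its average over a fixed ball. By the Poincar\'e inequality on compact domains and interior elliptic estimates, a subsequence converges smoothly on compact sets. The limit $\psi$ solves \eqref{prim} on all of $M$, and it satisfies \eqref{energy} by Fatou's lemma.

Now use \eqref{cacc} with a cut-off for $B(o,r)$, where $o$ is a fixed point, and let $r\to\infty$. The last term in \eqref{cacc} is at most $Cr^{-2}\|\nabla\psi\|_w^2$, so it tends to zero. Thus $X\le CY^{1/2}\|\nabla\psi\|_w$. By \eqref{energy} and Young's inequality,
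\begin{equation}\label{key}
X\le C\Lambda^{-1}Y+C\big(\Lambda^{j-2}DY\big)^{1/2}.
\end{equation}
Both $Y$ and $\Lambda^jD$ are bounded by $\int(\Lambda+R)^j|\nabla f|^2$, and $X\ge\int R^jf^2$. Multiplying \eqref{key} by $\Lambda$ therefore proves $(H_j)$. This completes the induction, and it shows that \eqref{key} holds for all $2\le j\le N$.

\step{Finiteness of the total curvature}
Put $\Theta(x,r)=\int_{B(x,r)}R^N$. In $(H_N)$, take $f$ to be a cut-off for $B(x,r)$ and $\Lambda=\lambda r^{-2}$, with $\lambda>0$. Since $V(x,2r)\le Cr^{2N}$, we get
\[
\Theta(x,r)\le\frac C\lambda\,\Theta(x,2r)+C\lambda^{N-1}.
\]
Fix $\lambda$ large and apply Lemma \ref{absorb}. The resulting bound on $\Theta(o,\varrho/4)$ does not depend on $\varrho$, and so
\begin{equation}\label{finite}
\int_MR^N<\infty .
\end{equation}

\step{Vanishing of the flux}
Finally, use \eqref{key} with $j=N$, $\Lambda=r^{-2}$, and $f$ a cut-off for $B(o,r)$. Set
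\[
\tau(r)=\int_{B(o,2r)\setminus B(o,r)}\big(R^N+r^{4-2N}R^2\big).
\]
By \eqref{finite}, H\"older's inequality and $V(o,2r)\le Cr^{2N}$, we have $\tau(r)\to0$ as $r\to\infty$. Moreover $Y\le Cr^{-2}\tau(r)$ and $\Lambda^{N-2}D\le Cr^2$. Hence
\[
\int_{B(o,r)}R^N\le X\le C\tau(r)+C\tau(r)^{1/2}\longrightarrow0 .
\]
We conclude that $R\equiv0$.
\end{proof}

\subsection{The Riemannian case}

For a general metric we have no closed forms playing the role of the powers of $\rho$. We recover scale invariance instead with a weight, as in the identity of \cite{ALL} for $n\ge5$.

Let $G$ be a positive harmonic function on an open set, and define
\[
q=-\frac{\nabla\log G}{n-2},\qquad \Phi_m=G^{\frac m{n-2}},\qquad
\mathcal D_mZ=\Phi_m^{-1}\Div(\Phi_mZ)=\Div Z-m\langle Z,q\rangle .
\]
Since $G$ is harmonic, $\Div\,q=(n-2)|q|^2$. Let $\psi$ solve $\Delta\psi=L$, which is the linearisation of the equation $R_{e^{2\psi}g}=0$. We write
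\[
p=\nabla\psi,\qquad H=\nabla^2\psi,\qquad \Xi=\tfrac12(p\otimes q+q\otimes p),\qquad \xi=\langle p,q\rangle,
\]
and we consider the vector fields
\[
Z_1=T(p),\qquad Z_2=H(p)-Lp,\qquad Z_3=\tfrac12|p|^2q .
\]

\begin{prop}\label{identity}
Let $m=n-4$ and $Z=Z_1+(n-3)Z_2+(n-1)(n-4)Z_3$. Then
\begin{equation}\label{sos}
\begin{split}
\mathcal D_mZ={}&\frac14\Big(\frac{R^2}{n-1}-|\Ric|^2\Big)+\Big|H_0-m\Xi_0-\frac E2\Big|^2+m\,|H_0+2\Xi_0|^2\\
&+\frac{m(n-2)}2\big(|p|^2|q|^2-\xi^2\big)+(n-3)\Ric(p,p).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Put $P=H_0-m\Xi_0$. We use \eqref{BB}, the decomposition $T=\frac{(n-1)(n-2)}nLg-E$, and the identity $\mathcal D_mq=2|q|^2$. They give
\begin{align*}
\mathcal D_mZ_1&=\tfrac{(n-1)(n-2)}nL(L-m\xi)-\langle E,P\rangle,\\
\mathcal D_mZ_2&=-\tfrac{n-1}nL(L-m\xi)+\langle H_0,P\rangle+\Ric(p,p),\\
\mathcal D_mZ_3&=\tfrac1nL\xi+\langle H_0,\Xi_0\rangle+|p|^2|q|^2 .
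\end{align*}
In $\mathcal D_mZ$, the terms containing $L$ add up to $\frac{n-1}nL^2=\frac{R^2}{4n(n-1)}$. Next we complete the square:
\[
-\langle E,P\rangle=|P-\tfrac12E|^2-\tfrac14|E|^2-|P|^2 .
\]
Since $|E|^2=|\Ric|^2-R^2/n$, this accounts for the first two terms of \eqref{sos}. Apart from $(n-3)\Ric(p,p)$, what remains is
\begin{align*}
&-|P|^2+(m+1)\langle H_0,P\rangle+m(m+3)\big(\langle H_0,\Xi_0\rangle+|p|^2|q|^2\big)\\
&\qquad=m\big(|H_0+2\Xi_0|^2+(n-1)|p|^2|q|^2-n|\Xi_0|^2\big).
\end{align*}
The proof is completed by the formula $n|\Xi_0|^2=\frac n2|p|^2|q|^2+\frac{n-2}2\xi^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmR}]
Assume that $M$ is non-compact, so that it is admissible.

\step{Coercivity}
Every term on the right of \eqref{sos} is non-negative, and the first one is at least $cR^2$. We also have $|E|\le R$, $\mathrm{tr}\,H=L$ and
\[
(n-2)H_0=2\big(H_0-(n-4)\Xi_0\big)+(n-4)(H_0+2\Xi_0).
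\]
It follows that $\mathcal D_{n-4}Z\ge c_0(R^2+|H|^2)$ for some $c_0=c_0(n,\kappa)>0$. Furthermore,
\[
\mathcal D_{n-4}Z_3=H(p,q)+|p|^2|q|^2\ge\tfrac12|p|^2|q|^2-\tfrac12|H|^2 .
\]
Set $Z'=Z+c_0Z_3$ and $W=(R^2+|H|^2+|p|^2|q|^2)^{1/2}$. Then $\mathcal D_{n-4}Z'\ge\frac{c_0}2W^2$ and $|Z'|\le CW|p|$. In particular $|\langle Z',q\rangle|\le CW^2$, which allows us to increase the exponent slightly. There is $\delta=\delta(n,\kappa)\in(0,1)$ such that
\begin{equation}\label{coerc}
\mathcal D_mZ'\ge cW^2\qquad\text{for }m=n-4+\delta .
\end{equation}
We keep this value of $m$ for the rest of the proof.

\step{Vanishing of the flux}
Fix $o\in M$ and $r\ge1$, and write $V=V(o,r)$. Choose a smooth connected domain $U$ with $B(o,3r)\subset U\subset B(o,4r)$, and let $G$ be its Dirichlet Green function with pole $o$. Let $\psi\in W^{1,2}_0(B(o,2r))$ solve $\Delta\psi=L$. By \eqref{gradpsi} and \eqref{morrey},
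\begin{equation}\label{pbound}
\int_{B(o,2r)}|p|^2\le Cr^{-2}V .
\end{equation}

Let $\chi$ be a cut-off for $B(o,r)$, and integrate $\Div(\chi^2\Phi_mZ')$ outside a small ball $B(o,t)$. On $\partial B(o,t)$ we have $\Phi_m=O(t^{-m})$ and $|Z'|=O(t^{-1})$. The boundary term is thus $O(t^{n-2-m})$, which tends to zero with $t$. From \eqref{coerc} and Young's inequality we get
\[
\int\chi^2\Phi_mW^2\le C\int|\nabla\chi|^2\Phi_m|p|^2 .
\]
We estimate the right side using Lemma \ref{comp}(d), the bound \eqref{pbound} and $V\le Cr^n$:
\[
\int_{B(o,r)}\Phi_mR^2\le C\Big(\frac{r^2}{V}\Big)^{\frac m{n-2}}\frac V{r^4}\le Cr^{n-4-m}=Cr^{-\delta}.
\]
Let $G_0$ be the Dirichlet Green function, with pole $o$, of a fixed small ball $U_0\subset B(o,1)$ centred at $o$. The maximum principle gives $G\ge G_0$ on $U_0$ for every $r$. Letting $r\to\infty$, we find $\int_{U_0}G_0^{m/(n-2)}R^2=0$. Hence $R(o)=0$, and $o$ was arbitrary.
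\end{proof}

The constant $\kappa$ cannot be replaced by the pointwise strict inequality $|\Ric|^2<R^2/(n-1)$. The Ricci tensor of a paraboloid of revolution in $\mathbb R^{n+1}$ has eigenvalues $(a,b,\dots,b)$ with $0<a\le b$, and there
\[
R^2-(n-1)|\Ric|^2=a\big(2(n-1)b-(n-2)a\big)>0 .
\]

\subsection{The case of Euclidean volume growth}

When there is no collapse, Proposition \ref{decay} controls the errors in the classical monotonicity formula for the divergence-free tensor $T$.

\begin{proof}[Proof of Theorem \ref{thmE}]
The manifold is admissible, and we may assume $\ve\le1/n$. Let $b$ be the function in Lemma \ref{CMlemma}. Fix a smooth non-increasing function $\zeta$ with $\zeta=1$ on $(-\infty,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Define
\[
F(r)=\int R\,\zeta(b/r),\qquad \theta=-\frac br\,\zeta'(b/r)\ge0 .
\]
Then $rF'(r)=\int R\,\theta$. By \eqref{morrey}, $F(r)\le Cr^{n-2}$ for large $r$.

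We test $\Div\,T=0$ against the field $\zeta(b/r)\,b\nabla b$. There is no contribution from the pole, since this field is bounded there. We obtain
\[
\int\zeta(b/r)\,\big\langle T,\tfrac12\nabla^2b^2\big\rangle=\int\theta\,T(\nabla b,\nabla b).
\]
Now $\mathrm{tr}\,T=\frac{n-2}2R$, and $T\le(\frac12-\ve)Rg$ by \eqref{pinch}. Therefore
\[
\frac{n-2}2F(r)\le\Big(\frac12-\ve\Big)rF'(r)+C\int_{\{b\le r\}}R\,\Big(|\nabla^2b^2-2g|+\big||\nabla b|^2-1\big|\Big).
\]
By Lemma \ref{CMlemma} and the first inequality in \eqref{morrey}, as $r\to\infty$ the last integral is at most
\[
o(1)\,r^n\|R\|_{2,B(o,2r)}\le o(1)\,r^n\|R\|_{1,B(o,8r)}\le o(1)\,F(32r).
\]
With $k=\frac{n-2}{1-2\ve}>n-2$, we have shown that
\[
kF(r)\le rF'(r)+o(1)\,F(32r).
\]

Choose $a\in(n-2,k)$, so that $I=\int_{r_0}^\infty r^{-a-1}F(r)\,dr$ is finite. Multiply the last inequality by $r^{-a-1}$ and integrate by parts on $[r_0,\infty)$. The result is $kI\le(a+o(1))I$, where $o(1)\to0$ as $r_0\to\infty$. Hence $I=0$ for large $r_0$, and $R\equiv0$.
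\end{proof}

\appendix

\section{Appendix: Analysis under non-negative Ricci curvature}

Throughout this appendix $(M^n,g)$ is complete and non-compact, $\Ric\ge0$, and $C=C(n)$. We use the Bishop--Gromov inequality freely.

\begin{lemma}\label{comp}
Let $B=B(x,r)$.
\begin{itemize}
\item[(a)] $V(x,t)\le C\frac tr\,V(x,r)$ for $t\le r$. In particular, $M$ has infinite volume.
\item[(b)] If $F$ is Lipschitz and $F_B$ is its average on $B$, then $\|F-F_B\|_{1,B}\le Cr\|\nabla F\|_{1,B}$.
\item[(c)] If $f\in W^{1,2}_0(B)$, then $\|f\|_{\frac{2n}{n-2},B}\le Cr\|\nabla f\|_{2,B}$.
\item[(d)] Let $U$ be a smooth connected domain with $B(x,3r)\subset U\subset B(x,4r)$. Its Dirichlet Green function $G$ with pole $x$ satisfies $G\le Cr^2/V(x,r)$ on $B(x,2r)\setminus B(x,r)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), we may assume $t\le r/6$. Take $z$ with $d(x,z)=r/3$. Then
\[
B(x,t)\subset B(z,r/3+t)\setminus B(z,r/3-t),\qquad B(z,r/3+t)\subset B,
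\]
and the Bishop--Gromov inequality at $z$ gives the claim. Part (b) is Buser's inequality \cite{Bu}.

Next, let $U$ be any smooth domain in $B(x,4r)$, and let $v$ solve $\Delta v=-1$ in $U$ with zero boundary values. Take $z$ with $d(x,z)=5r$. Laplacian comparison gives
\[
\Delta\,d(z,\cdot)^{-n}\ge2n\,d(z,\cdot)^{-n-2}\ge2n(9r)^{-n-2}
\]
weakly in $U$. The maximum principle then implies $v\le Cr^2$. It follows that $\lambda_1(U)\ge1/\sup v\ge r^{-2}/C$.

Part (c) follows from this eigenvalue bound and Saloff-Coste's inequality \cite{SC},
\[
\|f\|_{\frac{2n}{n-2},B}\le C\big(r\|\nabla f\|_{2,B}+\|f\|_{2,B}\big).
\]
For (d), note that $\int_UG=v(x)\le Cr^2$. If $r\le d(x,y)<2r$, then $G$ is positive and harmonic on $B(y,r)$. The Cheng--Yau gradient estimate \cite{CY} gives $G(y)\le C\|G\|_{1,B(y,r/2)}\le Cr^2/V(x,r)$.
\end{proof}

The next lemma is a standard absorption argument; compare \cite{IN}.

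\begin{lemma}\label{absorb}
Let $h\ge0$ be continuous, and let $\Theta(x,r)$ denote either $r^{4n}\|h\|_{2,B(x,r)}$ or $\int_{B(x,r)}h$. There is $C_0=C_0(n)$ with the following property. If $o\in M$, $\varrho>0$, $K\ge0$ and
\[
\Theta(x,r)\le\frac1{2C_0}\Theta(x,2r)+K\qquad\text{whenever }d(o,x)+2r\le\varrho,
\]
then $\Theta(o,\varrho/4)\le2C_0K$.
\end{lemma}

\begin{proof}
The ball $B(x,r)$ is covered by at most $C(n)$ balls of radius $r/4$ centred in it. Hence $\Theta(x,r)\le C_0\sup_{y\in B(x,r)}\Theta(y,r/4)$ for some $C_0(n)$. Let $S$ be the supremum of $\Theta(x,r)$ over all pairs with $d(o,x)+4r\le\varrho$. It is finite because $h$ is continuous. If $(x,r)$ is such a pair and $y\in B(x,r)$, then $(y,r/2)$ is such a pair too. Therefore $S\le\frac12S+C_0K$.
\end{proof}

\begin{lemma}[Colding--Minicozzi \cite{CM}]\label{CMlemma}
Suppose that $M$ has Euclidean volume growth, and let $o\in M$. There is a positive multiple $G$ of the minimal positive Green function with pole $o$ such that $b=G^{1/(2-n)}$ satisfies $b/d(o,\cdot)\to1$ at infinity, and
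\[
\lim_{r\to\infty}r^{-n}\int_{\{b\le r\}}\Big(|\nabla^2b^2-2g|^2+\big||\nabla b|^2-1\big|^2\Big)=0 .
\]
\end{lemma}

\section{Appendix: Inequalities for $(1,1)$-forms}

Let $\omega$ be the standard K\"ahler form of $\mathbb C^N$. The following lemma is a uniform version of Alexandrov's inequality for mixed discriminants.

\begin{lemma}\label{HRlemma}
Let $\alpha$ be a real $(1,1)$-form with $\ve\omega\le\alpha\le\omega$, and let $\Omega=\alpha^{j-2}\wedge\omega^{N-j}$ with $2\le j\le N$. There is $c=c(N,\ve)>0$ such that:
\begin{itemize}
\item[(a)] if $\beta\ge t\omega$ with $t\ge0$, then $\beta^2\wedge\Omega\ge c\,t^2\omega^N$;
\item[(b)] if $\gamma$ is a real $(1,1)$-form and $\gamma\wedge\omega\wedge\Omega=0$, then $\gamma^2\wedge\Omega\le-c\,|\gamma|^2\omega^N$.
\end{itemize}
\end{lemma}

\begin{proof}
A product of $N$ non-negative $(1,1)$-forms is non-negative and is monotone in each factor, which gives (a). The mixed Hodge--Riemann relation in bidegree $(1,1)$ \cite{Ti,DN} states that $\gamma^2\wedge\Omega<0$ whenever $\alpha>0$, $\gamma\ne0$ and $\gamma\wedge\omega\wedge\Omega=0$. The pairs $(\alpha,\gamma)$ with $\ve\omega\le\alpha\le\omega$, $|\gamma|=1$ and $\gamma\wedge\omega\wedge\Omega=0$ form a compact set, which gives (b).
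\end{proof}

\end{document}
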